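\documentclass[a4paper]{article}
\usepackage{geometry,amsmath,amssymb,amsthm}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbf{E}}
\renewcommand{\P}{\mathbf{P}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cQ}{\mathcal{Q}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Leb}{Leb}

\title{Highest peaks of the critical two-dimensional\\ stochastic heat flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

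\begin{abstract}
Consider the critical two-dimensional stochastic heat flow, started from the Lebesgue measure and observed at a fixed time. We prove that the largest mass it gives to a ball of radius $\epsilon$ in a bounded region is almost surely $\epsilon^2\exp((4+o(1))\sqrt{\log(1/\epsilon)})$. We also compute the area exponents of the lower level sets on this scale. The constants solve the constrained optimization problem of a time-inhomogeneous branching random walk. The comparison with that process rests on a bound for high moments, derived from a many-particle Hardy inequality.
\end{abstract}

\section{Introduction}

The \textit{critical two-dimensional stochastic heat flow} is a random measure built as follows. Let $\xi$ be a white noise on $\R_+\times\R^2$. Let $\varphi$ be a smooth, radial, non-increasing probability density supported in $B(0,1/2)$, and $\varphi_\delta=\delta^{-2}\varphi(\cdot/\delta)$. Given $\vartheta\in\R$, one solves the It\^o equation
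\begin{equation}\label{eq:she}
\partial_t u=\tfrac12\Delta u+\beta\,u\,(\varphi_\delta*\xi),\quad u_0=1,\qquad
\beta^2=\frac{2\pi}{\log(1/\delta)}+\frac{\vartheta+o(1)}{\log^2(1/\delta)},
\end{equation}
and lets $\delta\to0$. We fix $T>0$ and write $\cZ$ for the limit in law of $u_T(x)dx$ in the vague topology.

This window for $\beta$ was found by Bertini and Cancrini \cite{BC}, and the moments were computed by Gu, Quastel and Tsai \cite{GQT}. Caravenna, Sun and Zygouras \cite{CSZ1} constructed the flow from directed polymers, and Tsai \cite{Tsai} proved the convergence of \eqref{eq:she}. Our proofs apply to any subsequential limit, so they do not use uniqueness.

The measure $\cZ$ is singular, but it belongs to every H\"older space of negative index \cite{CSZ3}. Its averaged density $\epsilon^{-2}\cZ(B(x,\epsilon))$ therefore has unbounded peaks, which grow more slowly than any power of $1/\epsilon$. At a fixed point $x$ much more is known. Liu and Zygouras \cite{LZ} showed that the $q$-th moment of this density is $(\log(1/\epsilon))^{\binom q2+o(1)}$. Gu and Tsai \cite{GT} showed that its logarithm has Gaussian fluctuations with variance $\log\log(1/\epsilon)$. High moments and upper tails are studied by Ganguly and Nam \cite{GN}. To our knowledge, the height of the highest peak, that is, the modulus of continuity of $\cZ$, has not been determined.

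Below the critical window, Cosco, Nakajima and Zeitouni \cite{CNZ} obtained the leading order of the maximum of the Gaussian directed polymer. They found the constant of a branching random walk with decreasing variance, as studied in \cite{BK,FZ}. This is the closest earlier work, and the link between such walks and the extremes of two-dimensional polymers is due to them. The moments of growing order needed in that setting were estimated by Cosco and Zeitouni \cite{CZ} and, up to the quasi-critical regime, by Cosco and Nakajima \cite{CN}.

In this article we find the height of the peaks at criticality. We follow the method of Mallein \cite{Mal} for time-inhomogeneous branching random walks: the exponential tilt is allowed to depend on the generation, and is given by the Lagrange multiplier of an optimization problem with one constraint per generation. Here a generation is a spatial scale, and the tilt is the order of a moment.

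Two difficulties have to be overcome. First, moments of unbounded order are needed, with the exact constant and at the critical coupling. We obtain them from a Hardy inequality. Second, the measure passed from one scale to the next is singular, so the contributions of different scales do not factorize. We show that its roughness costs only a bounded factor at each step.

\paragraph*{Notation}
Positive constants $c,C$ may vary between occurrences. Unless stated otherwise, they depend only on $\varphi$, $\vartheta$ and $T$, and $\delta$ is small in terms of these data. The order $q$ of a moment is always an integer. We write $\P,\E$ for the law of the noise, $\|\cdot\|_q$ for the norm of $L^q(\P)$, and $\mathrm E$ for Brownian expectations. Appendix \ref{app} lists the main symbols.

\medskip
Section \ref{sub:flow} sets the notation for the flow, and Section \ref{sub:opt} explains where the constants come from. The main results are stated in Section \ref{sub:main}, and the moment estimate in Section \ref{sub:mom}.

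\subsection{Heat flow notation}\label{sub:flow}

Let $g_t(x)=(2\pi t)^{-1}e^{-|x|^2/2t}$ and $P_t\nu=g_t*\nu$, with $P_0\nu=\nu$. Set $V=\beta^2\varphi_\delta*\varphi_\delta$. This function is radial, non-increasing and supported in $B(0,\delta)$. It satisfies $\int V=\beta^2$ and $V\le C\beta^2\delta^{-2}$. By the Feynman--Kac formula, the solution at time $t$ started from a positive measure $\nu$ at time $s$ is the measure $Z_{s,t}\nu$ given by
\begin{equation}\label{eq:fk}
\langle\phi,Z_{s,t}\nu\rangle=\int\nu(dy)\,\mathrm E\Big[\phi(B_t)\,e^{\beta\int_s^t(\varphi_\delta*\xi)(dr,B_r)-V(0)(t-s)/2}\,\Big|\,B_s=y\Big].
\end{equation}
We write $Z_h=Z_{0,h}$, so that $u_h=Z_h\Leb$. These operators form a flow, they are independent over disjoint time intervals, and $\E Z_h\nu=P_h\nu$. The weight of a path in \eqref{eq:fk} involves $\xi$ only within distance $\delta$ of the path. Moreover
\begin{equation}\label{eq:mom}
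\E\langle\phi,Z_h\nu\rangle^q=\langle\phi^{\otimes q},e^{h\cH}\nu^{\otimes q}\rangle,\qquad \cH=\tfrac12\Delta+\cV,\quad \cV(x)=\sum_{i<j\le q}V(x_i-x_j).
\end{equation}

\subsection{The optimization problem}\label{sub:opt}

This section is heuristic, except for the identities \eqref{eq:HI} and \eqref{eq:dual}. Set $L=\log(1/\epsilon^2)$. The noise acting at a time of order $e^{-k}$ before $T$ adds a term of variance $1/k$ to the logarithm of the density. This term is roughly constant on squares of area $e^{-k}$. One thus expects a branching random walk with $L$ generations, $e^k$ individuals in generation $k$, and steps of variance $1/k$.

Tilting generation $k=vL$ with parameter $\theta_v\sqrt L$ selects a path that ends at height $\sqrt L\int_0^1\theta_v\,dv/v$. The mean number of individuals following it up to generation $vL$ is
\[
\exp\Big(L\int_0^v\Big(1-\frac{\theta_r^2}{2r}\Big)dr\Big),
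\]
and the path is populated only if this exponent is non-negative for every $v$. For branching random walks, Mallein \cite{Mal} proves that the optimal $\theta$ is non-decreasing, and increases only where the constraint is an equality. This leads us to
\begin{equation}\label{eq:theta}
\theta_v=\sqrt{2\min(v,b)},\qquad b\in(0,1].
\end{equation}
The height and the cost of this path are
\begin{equation}\label{eq:HI}
H(b)=\int_0^1\frac{\theta_v}{v}dv=\sqrt{2b}\,(2-\log b),\qquad I(b)=\int_0^1\frac{\theta_v^2}{2v}dv=b(1-\log b).
\end{equation}
Both functions are continuous and increasing, with $H(1)=2\sqrt2$ and $I(1)=1$. A direct computation gives
\begin{equation}\label{eq:dual}
\int_0^1\Big(\frac1{\theta_v}+\frac{\theta_v}{2v}\Big)dv=H(b)+\frac{1-I(b)}{\sqrt{2b}}.
\end{equation}

\subsection{Asymptotic of the highest peak and of the level sets}\label{sub:main}

Let $\Omega\subset\R^2$ be a non-empty bounded open set. The event $\{\cZ(\Omega)>0\}$ has probability one, by Clark and Tsai \cite{CT} or Nakashima \cite{Nak}. Our proofs do not use this fact, so we state the results on this event.

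\begin{theorem}[Highest peak]\label{thm:max}
Almost surely on $\{\cZ(\Omega)>0\}$, as $\epsilon\to0$,
\[
\log\sup_{x\in\Omega}\frac{\cZ(B(x,\epsilon))}{\epsilon^2}=4\sqrt{\log(1/\epsilon)}+O\big((\log(1/\epsilon))^{3/8}\big).
\]
\end{theorem}

\begin{theorem}[Level sets]\label{thm:level}
Let $b\in(0,1)$ and $\lambda_b=2\sqrt b\,(2-\log b)$, which ranges over $(0,4)$. Almost surely on $\{\cZ(\Omega)>0\}$, as $\epsilon\to0$,
\[
\Leb\Big\{x\in\Omega:\ \cZ(B(x,\epsilon))\ge\epsilon^2e^{\lambda_b\sqrt{\log(1/\epsilon)}}\Big\}=\epsilon^{2b(1-\log b)+o(1)}.
\]
\end{theorem}

\begin{remark}
The maximum of $e^L$ independent Gaussian variables of variance $\log L$ is close to $\sqrt{2L\log L}$. The constraints of Section \ref{sub:opt} thus change the order of magnitude suggested by the law at one point. We do not expect the exponent $3/8$ to be optimal.
\end{remark}

\subsection{Moment estimates}\label{sub:mom}

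\begin{theorem}\label{thm:mom}
There are $c_0,C>0$ such that for $0<s\le t$, $\delta^2\le t$ and $2\le q\le c_0\log(1/t)$,
\begin{equation}\label{eq:mom1}
\E\big[(P_su_{t-s}(x))^q\big]\le\Big(\frac{\log(1/s)}{\log(1/t)}\Big)^{\binom q2}\exp\Big(\frac{Cq^3}{\log(1/t)}\Big).
\end{equation}
Moreover, for each $q\ge2$ there is $C_q$ such that for $h\le T$, $s\le1/2$ and $\delta^2\le e^{-q/c_0}$,
\begin{equation}\label{eq:mom2}
\E\big[(P_su_h(x))^q\big]\le C_q(\log(1/s))^{\binom q2}.
\end{equation}
\end{theorem}

By Fatou's lemma, \eqref{eq:mom2} also removes the $o(1)$ from the upper bound of \cite{LZ} quoted above.

\medskip
Section \ref{sec:mom} proves Theorem \ref{thm:mom} and a corresponding lower bound. Section \ref{sec:step} turns them into estimates for one step of the branching structure. Theorems \ref{thm:max} and \ref{thm:level} are proved in Section \ref{sec:peaks}, by iterating along the path \eqref{eq:theta}.

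\section{Estimates of high moments}\label{sec:mom}

\subsection{A Hardy inequality}

We begin with two particles. Radial functions are identified with functions of the radius.

\begin{lemma}\label{lem:f}
There is a smooth radial solution of $\Delta f+Vf=0$ on $\R^2$ such that $0\le-\rho f'(\rho)\le1$ for all $\rho$. For $\rho\ge\delta$, it satisfies $-\rho f'(\rho)=1$ and $|f(\rho)-\log(1/\rho)|\le C$.
\end{lemma}

\begin{proof}
Let $f_1$ be the regular radial solution with $f_1(0)=1$, so that $-\rho f_1'(\rho)=\int_0^\rho V(r)f_1(r)r\,dr$. As long as $f_1$ is positive, it is non-increasing and $|f_1'(\rho)|\le C\beta^2\rho/\delta^2$. Hence $1-C\beta^2\le f_1\le1$ on $[0,\delta]$. The function $-\rho f_1'(\rho)$ is therefore non-decreasing, and for $\rho\ge\delta$ it equals a constant $c_\delta=\frac{\beta^2}{2\pi}(1+O(\beta^2))$. Take $f=f_1/c_\delta$. By \eqref{eq:she}, $f(\delta)=2\pi/\beta^2+O(1)=\log(1/\delta)+O(1)$.
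\end{proof}

Let $\gamma_r=g_r^{\otimes q}$. The next proof uses the classical vector field method for Hardy inequalities; see \cite{HHLT} for its many-particle form. The field is the logarithmic gradient of a product over pairs, as in \cite{Jas}, corrected by a small negative power of the perimeter of every triangle.

\begin{lemma}\label{lem:hardy}
Let $q\ge2$, $r>0$ and $\rho\ge\delta$ be such that $f(\rho)\ge40q$, and set $\eta=1/f(\rho)$. For every smooth bounded function $F$ on $(\R^2)^q$ with bounded gradient,
\begin{equation}\label{eq:hardy}
\int\Big(\cV F^2-\tfrac12|\nabla F|^2\Big)\gamma_r\le\Big[\binom q2\Big(\frac\eta{2r}+\frac{\eta^2}{\rho^2}\Big)+\binom q3\frac{8\eta^2}r\Big]\int F^2\gamma_r .
\end{equation}
\end{lemma}

\begin{proof}
Let $A\in W^{1,1}_{\rm loc}$ be a vector field such that $|A|^2$ and $\dv A$ are $\gamma_r$-integrable. Expand $\int|\nabla F-FA|^2\gamma_r\ge0$ and integrate by parts. This bounds the left side of \eqref{eq:hardy} by $\int\Gamma F^2\gamma_r$, where
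\[
\Gamma=\cV+\tfrac12\big(\dv A+|A|^2-x\cdot A/r\big).
\]
We construct $A=A'+A''$ so that $\Gamma$ is almost everywhere at most the bracket in \eqref{eq:hardy}.

Write $d_{ij}=|x_i-x_j|$. For a set $\sigma=\{i,j,l\}$ of three indices, let
\[
S_\sigma=d_{ij}+d_{il}+d_{jl},\qquad U_\sigma=\frac1{S_\sigma}\Big(\frac1{d_{ij}}+\frac1{d_{il}}+\frac1{d_{jl}}\Big)\ge\frac9{S_\sigma^2},\qquad U=\sum_\sigma U_\sigma .
\]
Since $d_{ij}+d_{il}\ge S_\sigma/2$, we have $\frac1{d_{ij}d_{il}}\le\frac2{S_\sigma}(\frac1{d_{ij}}+\frac1{d_{il}})$. Consequently
\begin{equation}\label{eq:triple}
\sum_i\sum_{\{j,l\}\not\ni i}\frac1{d_{ij}d_{il}}\le4U .
\end{equation}

\emph{Pairs.} Let $w(z)=\nabla f(z)/f(z)$ for $|z|\le\rho$, and $w(z)=-\eta z/|z|^2$ for $|z|>\rho$. By Lemma \ref{lem:f}, $w$ is odd and Lipschitz, $|w(z)|\le\eta/|z|$, and $V+\dv w+|w|^2\le\eta^2/\rho^2$ almost everywhere. Set $A'_i=\sum_{j\ne i}w(x_i-x_j)$. Then
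\[
x\cdot A'=\sum_{i<j}(x_i-x_j)\cdot w(x_i-x_j)\ge-\binom q2\eta.
\]
Using \eqref{eq:triple} for the cross terms of $|A'|^2$, we obtain
\begin{equation}\label{eq:pairs}
\cV+\tfrac12\big(\dv A'+|A'|^2-x\cdot A'/r\big)\le\binom q2\Big(\frac\eta{2r}+\frac{\eta^2}{\rho^2}\Big)+4\eta^2U .
\end{equation}

\emph{Triangles.} Set $\kappa=16\eta^2$ and $A''=-\kappa\sum_\sigma\nabla\log S_\sigma$. The function $S_\sigma$ is a norm on the four-dimensional space of relative positions. The first and second derivatives of $\log S_\sigma$ are $O(1/S_\sigma)$ and $O(U_\sigma)$, and $U_\sigma$ is locally integrable, so $A''$ is admissible.

If $\alpha_i$ are the angles of the triangle, then $|\nabla_iS_\sigma|^2=2+2\cos\alpha_i$. As $\sum\cos\alpha_i\le3/2$, we have $|\nabla S_\sigma|^2\le9$. Since $\Delta d_{ij}=2/d_{ij}$, this gives $\Delta\log S_\sigma\ge2U_\sigma-9/S_\sigma^2\ge U_\sigma$. Together with homogeneity and the Cauchy--Schwarz inequality, it follows that
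\begin{equation}\label{eq:tri}
\tfrac12\dv A''\le-\tfrac\kappa2U,\qquad-\frac{x\cdot A''}{2r}=\binom q3\frac\kappa{2r},\qquad\tfrac12|A''|^2\le\frac{q^2\kappa^2}4\sum_\sigma\frac9{S_\sigma^2}\le\frac{q^2\kappa^2}4U .
\end{equation}

\emph{The mixed term.} We have
\[
A'\cdot A''\le\sum_i\sum_{m\ne i}\sum_{\{j,l\}\not\ni i}\frac{\eta}{d_{im}}\,\frac{2\kappa}{S_{\{i,j,l\}}}.
\]
In each term one of $j,l$, say $j$, differs from $m$, and $S_{\{i,j,l\}}\ge2d_{ij}$. For given $i$, each ordered pair $(j,m)$ arises at most $q$ times. Thus $A'\cdot A''\le8q\kappa\eta U$ by \eqref{eq:triple}.

Add this bound to \eqref{eq:pairs} and \eqref{eq:tri}. The total coefficient of $U$ is $\eta^2(4-8+64q^2\eta^2+128q\eta)$, which is negative because $q\eta\le1/40$.
\end{proof}

\subsection{Upper bounds and proof of Theorem \ref{thm:mom}}

For $0<s\le r$, let $F_{s,r}=(e^{(r-s)\cH}\gamma_s)/\gamma_r$.

\begin{lemma}\label{lem:L2}
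If $c_0$ is small enough, then for $0<s\le t$, $\delta^2\le t$ and $2\le q\le c_0\log(1/t)$,
\[
\|F_{s,t}\|_{L^2(\gamma_t)}\le\Big(\frac{\log(s\vee\delta^2)}{\log t}\Big)^{\binom q2}\exp\Big(\frac{Cq^3}{\log(1/t)}\Big).
\]
\end{lemma}

\begin{proof}
The value $F_{s,r}(x)$ is the mean of $\exp\int_s^r\cV$ along a Brownian bridge from $(0,0)$ to $(r,x)$. It is therefore smooth and bounded, with bounded derivatives in $x$. We have $F_{s,s}=1$, and integration by parts gives
\begin{equation}\label{eq:energy}
\frac12\frac d{dr}\int F_{s,r}^2\gamma_r=\int\Big(\cV F_{s,r}^2-\tfrac12|\nabla F_{s,r}|^2\Big)\gamma_r .
\end{equation}
For $r=e^{-k}\in[\delta^2,t]$, apply Lemma \ref{lem:hardy} with $\rho=\sqrt r$. This is allowed when $c_0$ is small, and $\eta=2/k+O(k^{-2})$. We find
\[
\frac d{dr}\log\|F_{s,r}\|_{L^2(\gamma_r)}\le\frac1r\Big(\binom q2\frac1k+\frac{Cq^3}{k^2}\Big).
\]
Integrate over $[s\vee\delta^2,t]$. The remaining times $r\le\delta^2$ contribute at most $\delta^2\sup\cV\le Cq^2\beta^2\le Cq^2/\log(1/t)$.
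\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:mom}]
By \eqref{eq:mom}, the symmetry of $e^{h\cH}$ and translation invariance,
\[
\E\big[(P_su_{t-s}(x))^q\big]=\int F_{s,t}\gamma_t\le\|F_{s,t}\|_{L^2(\gamma_t)},
\]
which gives \eqref{eq:mom1}. For \eqref{eq:mom2}, take $t=s+h$ and $r_0=e^{-q/c_0}$. Lemma \ref{lem:L2} controls the times $r\le r_0$. For $r\ge r_0$, apply Lemma \ref{lem:hardy} with $\rho=\sqrt{r_0}$ in \eqref{eq:energy}. It bounds the logarithmic derivative of the norm by a constant depending on $q$.
\end{proof}

From now until the end of Section \ref{sec:step}, we assume that
\begin{equation}\label{eq:standing}
t=e^{-k},\qquad k\ge k_*,\qquad\delta\le t,
\end{equation}
where $k_*\ge\log(1/T)$ is a sufficiently large constant.

\begin{lemma}\label{lem:two}
Let $h\in[t/4,t]$, $0<s\le2t$, $0\le\tau\le t$ and $2\le q\le20\sqrt k$. For every positive measure $\nu$,
\[
\|P_sZ_hP_\tau\nu(x)\|_q\le C\Big(\frac ts\cdot\frac t{\tau\vee\delta^2}\Big)^{q/2k}P_{8t}\nu(x).
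\]
\end{lemma}

\begin{proof}
By Minkowski's inequality, we may take for $\nu$ the unit mass at a point $y$. We may also take $\tau>0$, since the moment \eqref{eq:mom} is continuous at $\tau=0$. Set $r_1=s+h/2$ and $r_2=\tau+h/2$. Both are at least $t/8$, and their sum is at most $4t$. Write $e^{h\cH}=e^{h\cH/2}e^{h\cH/2}$ in \eqref{eq:mom} and use the Cauchy--Schwarz inequality:
\[
\E\big[(P_sZ_hP_\tau\nu(x))^q\big]\le\|F_{s,r_1}\|_{L^2(\gamma_{r_1})}\|F_{\tau,r_2}\|_{L^2(\gamma_{r_2})}\Big(\sup_z\sqrt{g_{r_1}(z-x)g_{r_2}(z-y)}\Big)^q .
\]
The supremum equals $(2\pi\sqrt{r_1r_2})^{-1}e^{-|x-y|^2/4(r_1+r_2)}$, which is at most $Cg_{8t}(x-y)$. We conclude by Lemma \ref{lem:L2}. Indeed $q^3/k\le400q$ and $\log(\log s/\log r_1)\le(\log(t/s)+C)/k$, and the same inequality holds for $\tau\vee\delta^2$ and $r_2$.
\end{proof}

\subsection{A lower bound}

We use Royen's Gaussian correlation inequality \cite{Roy}: a centred Gaussian measure $\mu$ satisfies $\mu(K\cap K')\ge\mu(K)\mu(K')$ for all symmetric convex sets $K,K'$. Its use for moments of the heat equation comes from Feng \cite{Feng} and from \cite{CSZ2}.

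\begin{lemma}\label{lem:lowmom}
Let $4k^{3/4}\le D\le5k^{3/4}$, $s=te^{-D}$ and $h\in[t/2,t]$. Let $Q'\subset Q$ be squares of areas $s$ and $t$, and let $\nu(Q)=mt>0$. For $2\le q\le10\sqrt k$,
\[
\E\Big[\Big(\frac{Z_h\nu(Q')}{ms}\Big)^q\Big]\ge\exp\Big(\frac{q^2D}{2k}-C\sqrt k\Big).
\]
\end{lemma}

\begin{proof}
Put the centre of $Q'$ at the origin. By Jensen's inequality, the moment decreases when we average out the noise in $[0,h/2]$, that is, when we replace $Z_h\nu$ by $Z_{h/2,h}P_{h/2}\nu$. We have $P_{h/2}\nu(y)\ge cm\,e^{-4|y|^2/t}$ and $1/s\ge g_s$. Let $B^1,\dots,B^q$ be independent Brownian motions with initial density $g_s$. By \eqref{eq:mom}, the moment is at least
\[
c^q\,\mathrm E\Big[\prod_i\one_{Q'}(B^i_0)e^{-4|B^i_{h/2}|^2/t}\prod_{i<j}e^{\int_0^{t/4}V(B^i_r-B^j_r)dr}\Big].
\]
Replace the time integrals by Riemann sums. Each factor is then a mixture of indicators of symmetric convex sets of a centred Gaussian vector, because this class of functions is stable under products. Apply the correlation inequality repeatedly and pass to the limit. We obtain the lower bound $c^qM_2^{\binom q2}$, where
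\[
M_2=\mathrm E\exp\int_0^{t/4}V(z_r)dr,\qquad z=B^1-B^2.
\]

The process $z$ has generator $\Delta$. Let $\rho=\sqrt t/k$, let $\zeta$ be the exit time of $z$ from $B(0,\rho)$, and condition on $z_0$ with $|z_0|\le k\sqrt s$. Stopped at $\zeta\wedge(t/4)$, the process $e^{\int_0^rV(z)}f(z_r)/f(z_0)$ is a positive martingale. It defines a law $\tilde{\mathrm P}$, under which $|z|^2$ has drift $4+4z\cdot\nabla f/f\ge1$. Hence $\tilde{\mathrm P}(\zeta>t/4)\le4\rho^2/t=4/k^2$, and
\[
\mathrm E\Big[e^{\int_0^{t/4}V(z_r)dr}\,\Big|\,z_0\Big]\ge\frac{f(z_0)}{f(\rho)}\tilde{\mathrm P}(\zeta\le t/4)\ge\Big(1+\frac{D/2-2\log k}{f(\rho)}\Big)\Big(1-\frac4{k^2}\Big).
\]
Here $f(\rho)=k/2+O(\log k)$, and the event $|z_0|>k\sqrt s$ has probability $e^{-k^2/4}$. Therefore $\log M_2\ge D/k-Ck^{-1/2}$, which proves the lemma.
\end{proof}

\section{Estimates for one step}\label{sec:step}

We now start the flow from a rough measure. We describe its size near $x$, at scale $\sqrt t$, by the maximal function
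\[
\nu_t^*(x)=\sup_{y\in\R^2,\ 0<\tau\le t}e^{-|x-y|/\sqrt t}\,(\tau/t)^{1/2}P_\tau\nu(y).
\]
Its logarithm plays the role of the position of an individual. From the definition,
\begin{equation}\label{eq:star1}
\nu^*_t(y)\le e^{|x-y|/\sqrt t}\nu_t^*(x),\qquad P_{8t}\nu(x)=P_{7t}P_t\nu(x)\le C\nu_t^*(x).
\end{equation}
Let $Q$ be a square of side $\ell\le\sqrt t$, and $y$ the point of $\overline Q$ closest to $x$. Since $\nu(Q)\le C\ell^2P_{\ell^2}\nu(y)$,
\begin{equation}\label{eq:star2}
\nu(Q)\le C\ell\sqrt t\,e^{|x-y|/\sqrt t}\nu^*_t(x),\qquad P_{8t}(\one_Q\nu)(x)\le C\frac\ell{\sqrt t}\,\nu_t^*(x).
\end{equation}

\subsection{The Laplace transform of a step}

\begin{proposition}\label{prop:rough}
Let $h\in[t/2,t]$, $0<s\le2t$ and $2\le q\le10\sqrt k$. For every positive measure $\nu$,
\[
\|P_sZ_h\nu(x)\|_q\le C(t/s)^{q/2k}P_{8t}\nu(x)+C(t/s)^{q/k}e^{-10\sqrt k}\,\nu^*_t(x).
\]
\end{proposition}

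\begin{proof}
We switch off the noise near time $0$, and restore it one scale at a time. We may assume that $M=\nu^*_t(x)$ is finite. Let $j_0=\lceil100\sqrt k\rceil$, and let $J$ be the largest integer such that $te^{-J}\ge\delta^2$. By \eqref{eq:standing}, $J\ge j_0$. Set $\tau_j=te^{-j}$ for $j_0\le j\le J$, $\tau_{J+1}=0$, and
\[
X_j=P_sZ_{\tau_j,h}P_{\tau_j}\nu(x).
\]
We have to bound $X_{J+1}$. As $qj_0/k\le C$, Lemma \ref{lem:two} gives $\|X_{j_0}\|_q\le C(t/s)^{q/2k}P_{8t}\nu(x)$. It is thus enough to prove that for $j_0\le j\le J$,
\begin{equation}\label{eq:incr}
\|X_{j+1}-X_j\|_q\le C\sqrt q\,(t/s)^{q/k}e^{-j/9}M .
\end{equation}

Let $\cG$ be generated by the noise in $[\tau_j,h]$, so that $X_j=\E[X_{j+1}|\cG]$. Tile the plane by squares $Q$ of side $\ell=\sqrt t\,e^{-j/4}\ge\delta$. Write $X_{j+1}$ as an integral over paths on $[0,h]$, as in \eqref{eq:fk}, and decompose it as
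\[
X_{j+1}=X^{\rm far}+\sum_QX^Q.
\]
Here $X^{\rm far}$ comes from the paths with $\sup_{r\le\tau_j}|B_r-B_0|>\ell$, and $X^Q$ from the other paths with $B_0\in Q$.

\emph{Paths that stay near their starting point.} The variable $X^Q$ depends only on $\cG$ and on the noise before time $\tau_j$ within distance $2\ell$ of $Q$. The squares therefore split into $25$ classes, within each of which the $X^Q$ are independent given $\cG$. We apply the Marcinkiewicz--Zygmund inequality conditionally, and then Minkowski's inequality in $L^{q/2}$:
\[
\Big\|\sum_Q\big(X^Q-\E[X^Q|\cG]\big)\Big\|_q\le C\sqrt q\Big(\sum_Q\|X^Q\|_q^2\Big)^{1/2}.
\]
Let $m_Q=P_{8t}(\one_Q\nu)(x)$. Dropping the restriction on the paths, Lemma \ref{lem:two} gives $\|X^Q\|_q\le C(te^j/s)^{q/2k}m_Q$. By \eqref{eq:star1} and \eqref{eq:star2},
\[
\sum_Qm_Q^2\le\Big(\sup_Qm_Q\Big)P_{8t}\nu(x)\le Ce^{-j/4}M^2 .
\]
As $q/2k\le1/72$, this part satisfies \eqref{eq:incr}.

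\emph{The other paths.} These have Brownian probability at most $4e^{-\ell^2/4\tau_j}=4\exp(-e^{j/2}/4)$. A Gaussian computation gives
\[
\mathrm E\big[g_{s+h-\tau_j}(x-B_{\tau_j})^2\,\big|\,B_0=y\big]^{1/2}\le Cg_{8t}(x-y).
\]
By the Cauchy--Schwarz inequality, $\|X^{\rm far}\|_1\le C\exp(-e^{j/2}/8)M$. Lemma \ref{lem:two} also gives $\|X^{\rm far}\|_{2q}\le\|X_{j+1}\|_{2q}\le C(te^j/s)^{q/k}M$. We interpolate, with weight $1/(2q-1)$ on the $L^1$ norm, and get
\[
\|X^{\rm far}\|_q\le C(t/s)^{q/k}\exp\Big(j-\frac{e^{j/2}}{16q}\Big)M\le C(t/s)^{q/k}e^{-j}M,
\]
because $j\ge100\sqrt k\ge q$. The same bound holds for $\E[X^{\rm far}|\cG]$, and \eqref{eq:incr} follows.
\end{proof}

The next estimate replaces the many-to-one lemma. Up to a constant factor, it bounds the $L^q$ norm of a step by that of the exponential of a centred Gaussian variable of variance $D/k$.

\begin{corollary}\label{cor:step}
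Let $h\in[t/2,t]$, $2\le D\le k$, $s=te^{-D}$ and $8\le q\le10\sqrt k$. Then
\[
\|(Z_h\nu)^*_s(x)\|_q\le Ce^{qD/2k}\,\nu_t^*(x).
\]
\end{corollary}

\begin{proof}
Set $s_j=se^{-j}$. If $s_{j+1}<\tau\le s_j$ and $|y-y'|\le\sqrt{s_j}$, then $g_\tau(y'-\cdot)\le Cg_{2s_j}(y-\cdot)$. Hence, for every positive measure $\mu$,
\begin{equation}\label{eq:net}
\mu_s^*(x)^q\le C^q\sum_{j\ge0}\ \sum_{y\in x+\sqrt{s_j}\Z^2}e^{-qj/2-q|x-y|/\sqrt s}\,\big(P_{2s_j}\mu(y)\big)^q .
\end{equation}
We have $qD/k\le10\sqrt k$, $q/k\le1/4$ and $\sqrt t\ge2\sqrt s$. Proposition \ref{prop:rough} and \eqref{eq:star1} thus give
\[
\|P_{2s_j}Z_h\nu(y)\|_q\le Ce^{qD/2k+j/4}\,e^{|x-y|/(2\sqrt s)}\,\nu_t^*(x).
\]
Insert this in \eqref{eq:net}. The sum over $y$ is at most $Ce^j$, and $\sum_je^{j-qj/4}\le2$.
\end{proof}

\subsection{The probability of a large step}

\begin{lemma}\label{lem:dev}
In the setting of Lemma \ref{lem:lowmom}, assume that $\nu$ is carried by $Q$, and that $\nu_t^*(x)\le e^{9\sqrt k}m$ at the centre $x$ of $Q'$. Let $Y=Z_h\nu(Q')/(ms)$. Let $Y'\le Y$ be the contribution of the paths that stay within distance $k\sqrt t$ of their starting point. For every $a\in[0,\sqrt2]$,
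\[
\P\big(Y'\ge e^{aD/\sqrt k}\big)\ge\exp\big(-a^2D/2-Ck^{5/8}\big).
\]
\end{lemma}

\begin{proof}
Set $G=\log Y$ and $v=D/k$. We have $mY\le CP_sZ_h\nu(x)$, $P_{8t}\nu(x)\le Cm$, and $qD/k\le\sqrt k$ for $q\le10\sqrt k$. By Proposition \ref{prop:rough} and Lemma \ref{lem:lowmom}, there is $C_1\ge1$ such that
\[
\big|\log\E e^{qG}-q^2v/2\big|\le C_1\sqrt k\qquad\text{for }2\le q\le10\sqrt k .
\]
Let $p=\lceil2\sqrt{C_1}\,k^{3/8}\rceil$, so that $p^2v/2\ge8C_1\sqrt k$, and let $q=\lceil a\sqrt k\rceil+2p$. Let $\hat\P$ be the law with density $e^{qG}/\E e^{qG}$. Markov's inequality, with the moments of orders $q\pm p$, gives
\[
\hat\P(|G-qv|>pv)\le2e^{-p^2v/2+2C_1\sqrt k}\le\tfrac12 .
\]
Consequently
\[
\P\big(G\ge(q-p)v\big)\ge\tfrac12e^{-q(q+p)v}\,\E e^{qG}\ge\exp\big(-a^2D/2-Ck^{5/8}\big).
\]
On this event $Y\ge2e^{aD/\sqrt k}$, because $pv\ge\log2$. Finally, $\P(Y-Y'\ge1)\le\E(Y-Y')\le4e^{D-k^2/4}$, which is negligible in comparison.
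\end{proof}

\section{Highest peak and level sets}\label{sec:peaks}

Fix $b\in(0,1]$, and let $\theta$ be given by \eqref{eq:theta}. In this section $L$ is a sufficiently large integer, and $\delta\le e^{-L}$. Let $n=\lfloor L^{1/4}-k_*^{1/4}\rfloor$. For $0\le i\le n$, set
\[
k_i=(L^{1/4}-n+i)^4,\qquad t_i=e^{-k_i},\qquad T_i=T-t_i+t_n .
\]
Then $k_*\le k_0\le C$, $k_n=L$, $T_n=T$ and $i\le k_i^{1/4}$. For $i<n$, we have $D_i:=k_{i+1}-k_i\in[4k_i^{3/4},5k_i^{3/4}]$ and $T_{i+1}-T_i\in[t_i/2,t_i]$.

Let $\cF_i$ be generated by the noise up to time $T_i$, and set
\[
\nu_i=u_{T_i}(x)dx,\qquad W_i(x)=(\nu_i)^*_{t_i}(x).
\]
Since $\nu_{i+1}=Z_{T_i,T_{i+1}}\nu_i$, the results of Section \ref{sec:step} apply to each step conditionally on $\cF_i$. We write $\cQ_k$ for the set of squares of the grid $e^{-k/2}\Z^2$.

\subsection{Upper bound with a non-decreasing tilt}

Set $q_i=\lceil\sqrt L\,\theta_{k_i/L}\rceil=\lceil\sqrt{2\min(k_i,bL)}\,\rceil$, which lies in $[8,10\sqrt{k_i}]$, and
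\[
\Sigma_i(q)=\Big(\sum_{x\in\sqrt{t_i}\Z^2}\big(e^{-|x|}W_i(x)\big)^q\Big)^{1/q}.
\]

\begin{proposition}\label{prop:up}
For $0\le i\le n$,
\[
\E\,\Sigma_i(q_i)\le\exp\Big(\sqrt L\int_0^{k_i/L}\Big(\frac1{\theta_v}+\frac{\theta_v}{2v}\Big)dv+Ck_i^{1/4}\Big).
\]
\end{proposition}

\begin{proof}
By \eqref{eq:net} and \eqref{eq:mom2}, $\E W_0(x)^8\le C\sum_je^{-3j}(k_0+j)^{28}\le C$. Hence $\E\Sigma_0(q_0)\le\E\Sigma_0(8)\le C$.

For $i<n$, assign each point of $\sqrt{t_{i+1}}\Z^2$ to a nearest point of $\sqrt{t_i}\Z^2$. Each point of the coarser grid receives at most $Ce^{D_i}$ points. Corollary \ref{cor:step} and \eqref{eq:star1} give
\[
\E\big[\Sigma_{i+1}(q_i)^{q_i}\,\big|\,\cF_i\big]\le C^{q_i}\exp\Big(D_i+\frac{q_i^2D_i}{2k_i}\Big)\Sigma_i(q_i)^{q_i}.
\]
Since $\theta$ is non-decreasing, $\Sigma_{i+1}(q_{i+1})\le\Sigma_{i+1}(q_i)$. By the conditional Jensen inequality,
\[
\E\,\Sigma_{i+1}(q_{i+1})\le C\exp\Big(D_i\Big(\frac1{q_i}+\frac{q_i}{2k_i}\Big)\Big)\E\,\Sigma_i(q_i).
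\]
Let $q(k)=\sqrt{2\min(k,bL)}$. The function $1/q(k)+q(k)/2k$ has derivative $O(k^{-3/2})$, and $D_i^2\le25k_i^{3/2}$. The exponent above is therefore at most $C$ plus the integral of this function over $[k_i,k_{i+1}]$. We multiply these bounds and use $i\le k_i^{1/4}$.
\end{proof}

Take $b=1$ in this proposition; the variables $W_i$ do not depend on $b$. The integral term becomes $2\sqrt{2k_i}$, and $3-2\sqrt2>1/10$. By \eqref{eq:star1} and Markov's inequality, we obtain the frontier estimate
\begin{equation}\label{eq:frontier}
\P(E_i^c)\le C_\Omega\,e^{-\sqrt{k_i}/10},\qquad\text{where }E_i=\Big\{\sup_{x\in\Omega}W_i(x)\le e^{3\sqrt{k_i}}\Big\}\in\cF_i .
\end{equation}

\subsection{Number of squares following the optimal path}

\begin{proposition}\label{prop:low}
Let $\phi:\R^2\to[0,1]$ be continuous with compact support in $\Omega$. Let $N$ be the number of squares $Q\in\cQ_L$ contained in $\Omega$ such that
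\[
e^L\nu_n(Q)\ge\exp\big(H(b)\sqrt L-CL^{3/8}\big).
\]
For a suitable $C$, and for $L$ large enough in terms of $\phi$, $\Omega$ and $b$,
\[
\P\Big(\langle\phi,\nu_n\rangle>1/L,\ N<e^{(1-I(b))L-CL^{7/8}}\Big)\le2L^{-2}.
\]
\end{proposition}

\begin{proof}
Let $i_0$ be the first index such that $k_{i_0}\ge\sqrt L$. For $i_0\le i<n$ and a constant $C_2$ chosen below, set
\[
a_i=\big(1-C_2k_i^{-1/8}\big)\sqrt{2\min(1,bL/k_i)}\in[0,\sqrt2],\qquad m_{i_0}=L^{-4},\qquad m_{i+1}=m_ie^{a_iD_i/\sqrt{k_i}} .
\]
Call $Q\in\cQ_{k_i}$ \emph{good} if $Q\subset\Omega$ and $\nu_i(Q)\ge m_it_i$. Let $N_i$ be the number of good squares.

\emph{The first generation.} Let $\psi=P_{T-T_{i_0}}\phi\le1$, so that $\E[\langle\phi,\nu_n\rangle|\cF_{i_0}]=\langle\psi,\nu_{i_0}\rangle$. By Markov's inequality,
\begin{equation}\label{eq:start}
\P\big(\langle\phi,\nu_n\rangle>1/L,\ \langle\psi,\nu_{i_0}\rangle<L^{-3}\big)\le L^{-2}.
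\end{equation}
Let $\Omega'$ be the union of the squares of $\cQ_{k_{i_0}}$ contained in $\Omega$. Its complement stays at a positive distance from the support of $\phi$. Hence $\langle\psi\one_{\R^2\setminus\Omega'},\nu_{i_0}\rangle$ has mean $O(t_{i_0})=O(e^{-\sqrt L})$.

Outside an event of probability $o(L^{-2})$, the inequality $\langle\psi,\nu_{i_0}\rangle\ge L^{-3}$ therefore implies $\nu_{i_0}(\Omega')\ge L^{-3}/2$. The squares of $\Omega'$ that are not good carry mass at most $L^{-4}\Leb(\Omega)$. On $E_{i_0}$, each square carries at most $Ct_{i_0}e^{3\sqrt{k_{i_0}}}$, by \eqref{eq:star2}. We then have
\[
N_{i_0}\ge cL^{-3}e^{k_{i_0}-3\sqrt{k_{i_0}}}\ge\exp\big(k_{i_0}^{7/8}\big).
\]

\emph{One step.} Condition on $\cF_i$, and suppose that $E_i$ holds and $N_i\ge\exp(k_i^{7/8})$. Choose $N'\ge cN_i/k_i^2$ good squares at mutual distances greater than $4k_i\sqrt{t_i}$. Each chosen square $Q$ contains between $e^{D_i}/2$ and $e^{D_i}$ squares $Q'\in\cQ_{k_{i+1}}$. Lemma \ref{lem:dev} applies to the measure $\one_Q\nu_i$ and to each $Q'$, because $E_i$ holds and $m_i\ge L^{-4}\ge e^{-\sqrt{k_i}}$.

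Let $\chi_Q$ be the number of $Q'\subset Q$ for which the event of that lemma occurs, with $a=a_i$. All these $Q'$ are good. The variables $\chi_Q$ depend on disjoint regions of the noise, so they are conditionally independent. They are bounded by $e^{D_i}$, and their conditional means are at least
\[
\tfrac12\exp\big((1-a_i^2/2)D_i-Ck_i^{5/8}\big)\ge e^{-D_i}.
\]
By Chebyshev's inequality, their sum is at least half its mean, except with probability at most $4e^{4D_i}/N'\le\exp(-k_i^{7/8}/2)$. In that case
\begin{equation}\label{eq:growth}
\log N_{i+1}\ge\log N_i+(1-a_i^2/2)D_i-C_3k_i^{5/8},
\end{equation}
where $C_3$ does not depend on $C_2$. We have $(1-a_i^2/2)D_i\ge4C_2k_i^{5/8}$ and $k_{i+1}^{7/8}-k_i^{7/8}\le5k_i^{5/8}$. Choosing $C_2=(C_3+5)/4$ ensures that $N_{i+1}\ge\exp(k_{i+1}^{7/8})$, so the induction continues.

\emph{Conclusion.} Apart from \eqref{eq:start}, the exceptional probabilities, including \eqref{eq:frontier} for $i\ge i_0$, add up to $o(L^{-2})$. There are at most $L^{1/4}$ steps. Comparing sums with integrals in the definition of $m_n$ and in \eqref{eq:growth}, we get
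\begin{align*}
\log m_n&\ge\int_0^L\frac{\sqrt{2\min(k,bL)}}kdk-CL^{3/8}=H(b)\sqrt L-CL^{3/8},\\
\log N_n&\ge\int_0^L\big(1-\min(1,bL/k)\big)dk-CL^{7/8}=(1-I(b))L-CL^{7/8}.
\end{align*}
The first line shows that $N\ge N_n$, and the second ends the proof.
\end{proof}

\subsection{Proof of Theorems \ref{thm:max} and \ref{thm:level}}

\emph{The limit $\delta\to0$.} Fatou's lemma gives $\E\cZ\le\Leb$, so almost surely $\cZ$ does not charge the grid lines. For fixed $L$, the masses under $\nu_n=u_T(x)dx$ of finitely many squares, together with $\langle\phi,\nu_n\rangle$, therefore converge jointly in law to those under $\cZ$.

Let $\cQ'_L$ be the set of squares of $\cQ_L$ within distance $1$ of $\Omega$, and let $q=\lceil\sqrt{2bL}\rceil$. Proposition \ref{prop:up}, \eqref{eq:star2}, \eqref{eq:dual} and Fatou's lemma bound the mean of the $\ell^q$ norm below. By Markov's inequality and the Borel--Cantelli lemma, almost surely for all large $L$,
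\begin{equation}\label{eq:finalup}
\Big(\sum_{Q\in\cQ_L'}\big(e^L\cZ(Q)\big)^q\Big)^{1/q}\le\exp\Big(\Big(H(b)+\frac{1-I(b)}{\sqrt{2b}}\Big)\sqrt L+CL^{1/4}\Big).
\end{equation}

The event in Proposition \ref{prop:low} is an open condition on the variables above, so its probability bound also holds for $\cZ$. Apply the Borel--Cantelli lemma, for each function of a sequence of $\phi$ increasing to $\one_\Omega$. Almost surely on $\{\cZ(\Omega)>0\}$, for all large $L$,
\begin{equation}\label{eq:finallow}
\#\Big\{Q\in\cQ_L:\ Q\subset\Omega,\ e^L\cZ(Q)\ge e^{H(b)\sqrt L-CL^{3/8}}\Big\}\ge e^{(1-I(b))L-CL^{7/8}}>0 .
\end{equation}

\emph{From squares to balls.} For upper bounds, choose $L$ with $e^{-L/2}\in[\epsilon,2\epsilon]$. An open ball of radius $\epsilon$ then meets at most $9$ squares of $\cQ_L$. For lower bounds, choose $L$ with $e^{-L/2}\in[\epsilon/4,\epsilon/2]$. Then $Q\subset B(x,\epsilon)$ for every $Q\in\cQ_L$ and $x\in Q$. In both cases $L=2\log(1/\epsilon)+O(1)$.

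\begin{proof}[Proof of Theorem \ref{thm:max}]
Take $b=1$ in \eqref{eq:finalup} and \eqref{eq:finallow}. We have $I(1)=1$ and $H(1)\sqrt L=4\sqrt{\log(1/\epsilon)}+o(1)$, which gives both bounds.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:level}]
Note that $\lambda_b=\sqrt2H(b)$. Every point of the level set lies within distance $\epsilon$ of a square $Q\in\cQ'_L$ such that $e^L\cZ(Q)\ge ce^{H(b)\sqrt L}$. By \eqref{eq:finalup}, there are at most $\exp((1-I(b))L+O(L^{3/4}))$ such squares. The area is therefore at most $e^{-I(b)L+o(L)}=\epsilon^{2I(b)+o(1)}$.

Conversely, let $b'\in(b,1)$ be rational. Since $H(b')>H(b)$, the squares counted in \eqref{eq:finallow} with parameter $b'$ lie in the level set when $\epsilon$ is small. The area is thus at least $\epsilon^{2I(b')+o(1)}$. We let $b'$ decrease to $b$.
\end{proof}

\appendix
\section{Notation}\label{app}
\begin{itemize}
\item \emph{The flow.} $\delta$: mollification scale; $Z_{s,t}$: solution operator; $\cZ$: limiting measure at time $T$; $g_t$, $P_t$: heat kernel and semigroup.
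\item \emph{Moments.} $V$, $\cV$: pair potential and total potential; $f$: two-particle solution; $\gamma_r=g_r^{\otimes q}$; $F_{s,r}$: density of $e^{(r-s)\cH}\gamma_s$ with respect to $\gamma_r$.
\item \emph{Scales.} $k=\log(1/t)$: generation; $D$: length of a step; $\cQ_k$: grid squares of area $e^{-k}$; $\nu_t^*$: maximal function.
\item \emph{The optimal path.} $\theta$: tilt; $q_i$: order of the moment at step $i$; $H(b)$: height; $I(b)$: cost.
\end{itemize}

\end{document}
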